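\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathbf m}
\newcommand{\ml}{\mathcal{ML}}
\newcommand{\cone}{\mathcal C}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Random 3-manifolds do not fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Attaching 2-handles to a genus $g$ handlebody along a random system of $g-1$ curves gives a 3-manifold bounded by a torus. For $g=2$, Dunfield and D.~Thurston used non-classical interval exchanges to show that this manifold rarely fibers over the circle when the curve is chosen by length. They conjectured the same when the curve is chosen by a random walk on the mapping class group.

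We prove both statements in every genus. For random walks the probability of fibering decays exponentially. It also decays exponentially for manifolds with any first Betti number, closed ones included, that are glued by a random walk on the Torelli group. The obstruction is the leading coefficient of the Alexander polynomial. For curves chosen by length, we combine it with Gadre's uniform distortion theorem.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is how often a 3-manifold fibers over the circle. Let $V$ be a handlebody of genus $g\ge 2$, let $\Sigma$ be its boundary, and let $\Gamma$ be the mapping class group of $\Sigma$. Fix a system $\beta$ of $g-1$ disjoint simple closed curves on $\Sigma$ with connected complement. For $f\in\Gamma$, let $M(f)$ be the manifold obtained from $V$ by attaching 2-handles along $f(\beta)$.

The boundary of $M(f)$ is a torus, so its first Betti number $b_1$ is positive. Every compact connected orientable 3-manifold bounded by one torus has this form once $g$ is large enough. For $g=2$ these are the manifolds of tunnel number one.

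There are two standard ways to choose $f(\beta)$ at random. One can take $f$ to be the $n$-th step $w_n=g_1\cdots g_n$ of a random walk, where the $g_i$ are independent with a common law $\mu$. Or one can choose uniformly among the multicurves in the orbit $\Gamma\beta$ that have length at most $L$.

\subsection{The fibering question:}
By the work of Agol \cite{Ago} and Wise \cite{Wis}, every hyperbolic 3-manifold of finite volume has a finite cover that fibers. Dunfield and D.~Thurston \cite{Dun-DTh} asked how common fibering is without passing to a cover. For $g=2$, they proved that the probability of fibering tends to zero when the curve is chosen by length. For random walks they conjectured the same conclusion and supported it by experiments. To our knowledge, the random walk statement was not known in any genus, and the statement for length was not known for $g\ge 3$. We prove the following.

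\begin{theorem}[Random walks]\label{walk}
Let $g\ge 2$, and let $\mu$ be a probability measure whose support generates $\Gamma$ as a semigroup. There are $C,c>0$ such that, for all $n$,
\[
\mathbb P\bigl(M(w_n)\text{ fibers over the circle}\bigr)\le Ce^{-cn}.
\]
\end{theorem}

No symmetry or moment condition is imposed on $\mu$. In the next theorem, $\ml$ is the space of measured laminations on $\Sigma$.

\begin{theorem}[Counting]\label{count}
Let $g\ge 2$, and let $\ell$ be a continuous function on $\ml$ that is homogeneous of degree one and positive away from $0$, such as hyperbolic length. Among the multicurves $f(\beta)$ with $\ell(f(\beta))\le L$, the proportion for which $M(f)$ fibers over the circle tends to $0$ as $L\to\infty$.
\end{theorem}

Both proofs give more. For each fixed integer $k\ge2$, with the same estimates, $b_1=1$ and the leading coefficient of the Alexander polynomial is divisible by $k$. For a fibered manifold this coefficient is $\pm1$.

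A closed manifold glued by a random walk on $\Gamma$ typically has $b_1=0$ \cite{Dun-WTh}, and so does not fiber. The question for closed manifolds becomes meaningful when the homology is held fixed, which is done by walking on the Torelli group.

\begin{theorem}[Fixed homology]\label{torelli}
Let $M$ be a compact connected orientable 3-manifold whose boundary is empty or a union of tori. Split $M$ along a Heegaard surface $\Sigma$ of genus $g\ge3$ into a handlebody and a compression body. Let $\mu$ be a finitely supported probability measure whose support generates the Torelli group of $\Sigma$ as a semigroup, and let $M_n$ be obtained by regluing with $w_n$. There are $C,c>0$ such that $M_n$ fibers over the circle with probability at most $Ce^{-cn}$.
\end{theorem}

One case is left open. For a walk on all of $\Gamma$ and a manifold with several boundary tori, Proposition~\ref{oneclass} rules out any prescribed cohomology class, but we do not rule out all classes at once.

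\subsection{Magic sequences and magic words:}
In genus two, the fundamental group of $M(f)$ has two generators and one relator, and a criterion of Brown \cite{Bro} decides whether $M(f)$ fibers. Dunfield and Thurston run this criterion along the splitting sequence of a non-classical interval exchange that carries the attaching curve. They find a \emph{magic} splitting sequence after which fibering is impossible. Extending the method of Kerckhoff \cite{Ker}, they show that almost every expansion contains it.

The dynamical half of this argument is available in all genera. Gadre \cite{Gad} proved uniform distortion and normality for non-classical interval exchanges, and uniform distortion was also obtained by Avila and Resende \cite{Avi-Res}. The topological half does not carry over, because Brown's criterion needs a single relator.

We replace the magic sequence by a family of words $s(\m)Zs(\m')$ in Dehn twists about separating curves. Here $Z$ is fixed, and $\m,\m'$ are vectors of exponents. The word $Z$ acts trivially modulo $k$ on the homology of an infinite cyclic cover, but over $\Z$ it raises degrees by a large amount. Inserting it therefore tends to create a new leading term in the Alexander polynomial, with coefficient divisible by $k$.

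The main technical result, Theorem~\ref{magic}, says that this can fail in only two ways. Either $\m$ lies on a hypersurface determined by the part of the gluing to the left of the word, or $\m'$ lies on a hypersurface determined by the part to the right. This separation gives the exponential rate. A random walk contains linearly many such words, and in a fibered manifold all of them fail. So half of them fail on the same side, and these failures can be examined one after another.

Several ingredients come from earlier work. The action of mapping classes on the homology of abelian covers was studied by Looijenga \cite{Loo}, and the action of separating twists by Suzuki \cite{Suz}. Baik et al.\ \cite{Bai} used this action to study torsion in covers of random 3-manifolds. Moving a proximal element into general position by a finite set goes back to Abels, Margulis and Soifer \cite{AMS}. Extracting special blocks from a random walk, so as to avoid moment conditions, is borrowed from Gou\"ezel \cite{Gou}.

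\subsection{Outline of the paper:}
Section~\ref{alexander} writes the Alexander polynomial as a determinant of intersection numbers. Section~\ref{twists} shows that separating twists act irreducibly on the relevant exterior power. Section~\ref{words} constructs the magic words. Theorems~\ref{walk}, \ref{torelli} and~\ref{count} are proved in Sections~\ref{walks}, \ref{fixed} and~\ref{counting} respectively.

\section{Alexander polynomials from Heegaard diagrams}\label{alexander}

\subsection{Abelian covers:}
Let $H=H_1(\Sigma;\Z)$, written multiplicatively inside its group ring. We use two kinds of covers of $\Sigma$. One is the universal abelian cover $\Sigma_H$. The other is the infinite cyclic cover $\Sigma_\phi$ given by a primitive class $\phi\in H^1(\Sigma;\Z)$, with deck group $\langle t\rangle$.

For either cover, with deck group $A$, the first homology is a $\Z[A]$-module. It carries the form
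\[
\langle x,y\rangle=\sum_{h\in A}(x\cdot hy)\,h .
\]
This form is $\Z[A]$-linear in $x$ and satisfies $\langle y,x\rangle=-\overline{\langle x,y\rangle}$, where the bar inverts the elements of $A$. For lifts of two transverse closed curves in $\Sigma$, each crossing in $\Sigma$ contributes one signed monomial. It follows that projecting from $\Sigma_H$ to $\Sigma_\phi$ changes $\langle x,y\rangle$ by the ring homomorphism $h\mapsto t^{\phi(h)}$. We call this homomorphism \emph{specialization}.

Let $K$ be the field of fractions of $\Z[H]$, and put
\[
U=H_1(\Sigma_H;\Z)\otimes_{\Z[H]} K,\qquad U_\phi=H_1(\Sigma_\phi;\Z)\otimes_{\Z[t^{\pm1}]}\Q(t).
\]
Over these fields $H_0$ and $H_2$ vanish. By the Euler characteristic, both spaces have dimension $2g-2$.

A separating curve $c$ lifts to either cover, and we write $c$ also for a lift. The Dehn twist $T_c$ lifts to the product of the twists about all the lifts of $c$. With a suitable sign convention, its powers act on integral homology by
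\begin{equation}\label{twist}
T_c^m=1+mN_c,\qquad N_c(x)=\langle x,c\rangle\, c .
\end{equation}
The operator $N_c$ does not depend on the lift or its orientation. It has rank at most one, and $N_c^2=0$.

\subsection{The determinant:}
A \emph{$\phi$-system} is a list of $g-1$ simple closed curves on which $\phi$ vanishes. Given two $\phi$-systems $\alpha$ and $\gamma$, choose oriented lifts to $\Sigma_\phi$ and set
\[
D_\phi(\alpha,\gamma)=\det\bigl(\langle\gamma_j,\alpha_i\rangle\bigr)\in\Z[t^{\pm1}].
\]
This is well defined up to a factor $\pm t^j$. Its \emph{leading coefficient} is the coefficient of the highest power of $t$, defined up to sign. The zero polynomial has leading coefficient $0$. For $f\in\Gamma$ we have $D_\phi(f\alpha,f\gamma)=D_{f^*\phi}(\alpha,\gamma)$.

To cover Theorem~\ref{torelli}, we allow two more kinds of $\beta$ in the definition of $M(f)$. It may be any system of $g-1$ disjoint curves for which $\partial M(f)$ is a union of tori. It may also be a \emph{cut system}, that is, $g$ disjoint curves with connected complement, and then we cap off the boundary sphere with a ball. In all cases $H^1(M(f);\Z)$ is the group of classes on $\Sigma$ that vanish on the meridians of $V$ and on $f(\beta)$. It depends only on the action of $f$ on $H$.

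Let $\phi$ be a primitive class that vanishes on the meridians of $V$. Handle slides realize all elementary changes of basis in $H^1(V;\Z)$. So $V$ has a cut system of meridians whose first curve is dual to $\phi$. Choose one, and let $\alpha(\phi)$ be the remaining $g-1$ curves.

Similarly, let $\psi$ be a primitive class that vanishes on $\beta$. If $\beta$ has $g-1$ curves, put $\beta(\psi)=\beta$. If $\beta$ is a cut system, define $\beta(\psi)$ by the construction above, applied to the handlebody that $\beta$ determines.

\begin{lemma}\label{det}
Let $\phi\in H^1(M(f);\Z)$ be primitive. The Alexander polynomial of $(M(f),\phi)$ is
\[
\Delta_\phi=D_\phi\bigl(\alpha(\phi),\,f\beta(f^*\phi)\bigr).
\]
If $\phi$ is the class of a fibration over the circle, then $\Delta_\phi$ has leading coefficient $\pm1$.
\end{lemma}

\begin{proof}
The cyclic cover of $V$ retracts to a line with $g-1$ loops attached at each integer. Its first homology is free of rank $g-1$ over $\Z[t^{\pm1}]$. The coordinates of a class are its intersection numbers with the lifted disks bounded by $\alpha(\phi)$. Each 2-handle adds the relation given by a lift of its attaching curve.

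In the closed case there is one additional attaching curve, which is dual to $\phi$. Consecutive lifts of this curve cobound a compact subsurface, so its class is killed by $t-1$. It is therefore zero in the free module, and gives no relation. In every case the matrix that defines $D_\phi$ is a square presentation matrix for the first homology of the cyclic cover of $M(f)$. This proves the formula.

For a fibration, the same module is presented by $t-h_*$, where $h_*$ is the action of the monodromy on the homology of the fiber. Two square presentation matrices of a module have the same determinant up to a unit.
\end{proof}

\section{Separating twists}\label{twists}

\subsection{A basis of separating curves:}
View $\Sigma$ as a cyclic chain of $g-1$ two-holed tori $\Sigma_i$. The piece $\Sigma_i$ is bounded by curves $y_i$ and $y_{i+1}$, with indices taken modulo $g-1$. The $y_i$ all represent the same class $y\in H$. For $g=2$ there is a single piece, whose two boundary circles are glued to each other.

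Cut $\Sigma_i$ along a curve $x_i$ to get a four-holed sphere with boundary $y_i,y_{i+1},x_i^+,x_i^-$. In this sphere choose an arc $e_i$ from $y_i$ to $y_{i+1}$ and an arc $e_i'$ from $x_i^+$ to $x_i^-$, so that the two arcs cross exactly once. Let $c_i$ be the band sum of $y_i$ and $y_{i+1}$ along $e_i$. Let $c_i'$ be the band sum of $x_i^+$ and $x_i^-$ along $e_i'$. Each of these bounds a one-holed torus in $\Sigma$ that contains $x_i$.

Arrange that the arcs $e_i$ join up to form a closed curve. Let $c_0$ be the boundary of a regular neighborhood of the union of this curve with $y_1$. It is also separating. The classes $y,x_1,\dots,x_{g-1}$ come from a cut system, so they are linearly independent in $H$.

\begin{lemma}\label{basis}
The lifts to $\Sigma_H$ and their orientations can be chosen so that
\[
\langle c_i',c_i\rangle=P_i:=(y-1)(x_i-1).
\]
The planes $U_i$ spanned by $c_i$ and $c_i'$ are non-degenerate and mutually orthogonal, and $U=\bigoplus_i U_i$. The class $c_0$ has a non-zero component in every $U_i$.
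\end{lemma}

\begin{proof}
The curves $c_i$ and $c_i'$ cross in four points near $e_i\cap e_i'$. The curve $c_i$ runs along $e_i$ twice, in opposite directions, and between the two passages it goes once around a curve of class $y^{\pm1}$. So a lift of $c_i$ follows two lifts of $e_i$ that differ by $y^{\pm1}$. In the same way, a lift of $c_i'$ follows two lifts of $e_i'$ that differ by $x_i^{\pm1}$. The four crossings therefore add up to $\pm h(1-y^{\pm1})(1-x_i^{\pm1})$ for some $h\in H$. This is a unit times $P_i$, and the unit is absorbed by the choice of $c_i'$.

Disjoint curves are orthogonal, and each curve is orthogonal to itself. So the $2g-2$ vectors $c_i,c_i'$ have a non-singular Gram matrix, and form a basis of $U$.

Finally, $c_0$ also runs along $e_i$ twice, going once around $y_1$ in between. The same count shows that $\langle c_0,c_i'\rangle$ is a unit times $P_i$, which is not zero.
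\end{proof}

\subsection{Irreducibility:}

\begin{proposition}\label{lie}
The operators $N_c$, with $c$ separating, generate the Lie algebra $\mathfrak{sl}(U)$ over $K$.
\end{proposition}

\begin{proof}
Let $\mathfrak g\subset\mathfrak{sl}(U)$ be the Lie algebra that they generate. By Lemma~\ref{basis}, $N_{c_i}$ and $N_{c_i'}$ are non-zero multiples of the two off-diagonal matrix units of $U_i$. So $\mathfrak g$ contains $\mathfrak{sl}(U_i)$. This settles the case $g=2$.

For $g\ge3$, consider the bounding pair map $\tau_i=T_{y_i}T_{y_{i+1}}^{-1}$. It acts trivially on $H$, so its lifts to $\Sigma_H$ commute with the deck group. It is the identity away from two annuli. The complement of these annuli has two components, one inside $\Sigma_i$ and one outside. Over each component, a lift of $\tau_i$ agrees with a single deck transformation.

Choose the lift that is the identity over the outer component. An arc that crosses $y_i$ once is changed by the class $y^{\pm1}$, so this lift acts as $y^{\pm1}$ over the inner component. Thus $\tau_i$ acts on $U_i$ as the scalar $y^{\pm1}$, and on every other $U_j$ as the identity.

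Since $\tau_iN_c\tau_i^{-1}=N_{\tau_i(c)}$, the algebra $\mathfrak g$ is invariant under conjugation by each $\tau_i$. The blocks $\Hom(U_j,U_i)$ with $i\ne j$ are joint eigenspaces for these conjugations, with distinct non-trivial characters. So $\mathfrak g$ contains each off-diagonal block of $N_{c_0}$. All these blocks are non-zero by Lemma~\ref{basis}.

The space $\Hom(U_j,U_i)$ is irreducible under $\mathfrak{sl}(U_i)\oplus\mathfrak{sl}(U_j)$, and so lies in $\mathfrak g$. Hence $\mathfrak g$ contains every off-diagonal matrix unit.
\end{proof}

Let $E=\bigwedge^{g-1}U$, and let $\widehat N_c$ be the derivation of $E$ induced by $N_c$. As $N_c$ has rank at most one, $T_c^m$ acts on $E$ by $1+m\widehat N_c$. Given separating curves $d_1,\dots,d_r$ and $\m\in\Z^r$, put
\[
s(\m)=T_{d_1}^{m_1}\cdots T_{d_r}^{m_r}.
\]
Its action on $E$ is
\begin{equation}\label{expand}
s(\m)=\sum_{S\subset\{1,\dots,r\}}\Bigl(\prod_{j\in S}m_j\Bigr)\widehat N_S ,
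\end{equation}
where $\widehat N_S$ is the product of the $\widehat N_{d_j}$ with $j\in S$, taken in increasing order. We write $i(\cdot,\cdot)$ for geometric intersection number.

\begin{corollary}\label{span}
There are separating curves $d_1,\dots,d_r$ for which the operators $\widehat N_S$ span $\End(E)$. They can be chosen with $d_1=c_1$, $d_r=c_1'$, and $i(d_j,d_{j+1})>0$ for all $j$.
\end{corollary}

\begin{proof}
The representation $E$ of $\mathfrak{sl}(U)$ is absolutely irreducible. By Proposition~\ref{lie} and Burnside's theorem, finitely many products of operators $\widehat N_c$ span $\End(E)$. List the curves in these products one after another.

Inserting more curves into the list preserves the spanning property. Any two curves are both crossed by some separating curve, for instance by the image of $c_1$ under a high power of a pseudo-Anosov map. So the other conditions can be met by insertions.
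\end{proof}

We fix this list for the rest of the paper.

\section{Magic words}\label{words}

\begin{theorem}[Magic words]\label{magic}
There are an integer $N\ge1$ and a non-empty open cone $\cone\subset H^1(\Sigma;\R)$ with the following property. Let $k\ge2$, put
\[
Z=\Bigl(\prod_{i=1}^{g-1}T_{c_i}^kT_{c_i'}^k\Bigr)^N,
\]
and let $\phi\in\cone$ be a primitive integral class. To each $\phi$-system $\alpha$ one can assign non-zero polynomials $F_{\phi,\alpha}$ and $G_{\phi,\alpha}$, in $r$ variables and of degree at most $r$, so that the following holds. For all $\phi$-systems $\alpha,\gamma$ and all $\m,\m'\in\Z^r$ with
\[
F_{\phi,\alpha}(\m)\ne0\quad\text{and}\quad G_{\phi,\gamma}(\m')\ne0,
\]
the leading coefficient of $D_\phi\bigl(\alpha,\,s(\m)Zs(\m')\gamma\bigr)$ is divisible by $k$. Moreover, $i(d_r,Zd_1)>0$.
\end{theorem}

\begin{proof}
Expand elements of $\Q(t)$ as Laurent series in $t^{-1}$. Let $\deg$ denote the highest exponent that occurs, with $\deg0=-\infty$. The degree of a vector, functional or matrix is the largest degree of its entries. We use the basis $c_1,c_1',c_2,c_2',\dots$ and the corresponding basis of the exterior power.

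\subsection*{\it Step 1:} We choose the cone. By Corollary~\ref{span}, each matrix unit of $\End(E)$ can be written as
\begin{equation}\label{units}
\mathsf e_{pq}=\sum_S\lambda_{pq,S}\,\widehat N_S,\qquad\lambda_{pq,S}\in K .
\end{equation}
Write each of the finitely many coefficients $\lambda_{pq,S}$, and each entry of each $\widehat N_S$, as a quotient of Laurent polynomials. Pick $\phi_0\in H^1(\Sigma;\R)$ that is injective on $H$ and positive on $y$ and on every $x_i$. Fix a norm on $H^1(\Sigma;\R)$.

Let $\cone$ be a small open cone around $\phi_0$. Each $\phi\in\cone$ then takes distinct values on the monomials of each chosen denominator. So for primitive $\phi\in\cone$, none of these denominators specializes to zero. Also, there are constants $C_1,\varepsilon_1>0$ such that, for all such $\phi$:
\begin{enumerate}
\item the specializations of all $\lambda_{pq,S}$ and all $\widehat N_S$ have degree at most $\kappa:=C_1\|\phi\|$;
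\item $\phi(y)$ and $\phi(x_i)$ are positive, and $\delta_i:=\phi(y)+\phi(x_i)\ge\varepsilon_1\|\phi\|$.
\end{enumerate}
Choose $N>4C_1/\varepsilon_1$. Neither $\cone$ nor $N$ depends on $k$. From now on fix a primitive $\phi\in\cone$.

Since $P_i$ specializes to a non-zero polynomial, the curves $c_i,c_i'$ also form a basis of $U_\phi$. Coordinates in this basis are intersection numbers divided by $P_i$ or $-\overline{P_i}$. So the matrix of $N_c$ on $U_\phi$ is the specialization of its matrix on $U$. In particular, \eqref{expand} and \eqref{units} hold on $E_\phi=\bigwedge^{g-1}U_\phi$, and $\deg s(\m)\le\kappa$ for every $\m$.

\subsection*{\it Step 2:} We show that $s(\m)$ puts vectors in general position. Precisely, let $\xi\in E_\phi^*$ and $w\in E_\phi$ be non-zero. We claim that there is a non-zero polynomial $F$ of degree at most $r$ such that
\begin{equation}\label{general}
F(\m)\ne0\quad\Longrightarrow\quad\deg\xi\bigl(s(\m)w\bigr)\ge\deg\xi+\deg w-\kappa .
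\end{equation}
For suitable $p$ and $q$, the value $\xi(\mathsf e_{pq}w)$ has degree $\deg\xi+\deg w$. By \eqref{units}, the number
\[
D=\max_S\ \deg\xi(\widehat N_Sw)
\]
is at least $\deg\xi+\deg w-\kappa$. Let $F(\m)$ be the coefficient of $t^D$ in $\xi(s(\m)w)$. By \eqref{expand}, this is a non-zero polynomial of degree at most one in each variable. It satisfies \eqref{general}.

\subsection*{\it Step 3:} We show that $Z$ is close to an operator of rank one on $E_\phi$. By \eqref{twist} and Lemma~\ref{basis}, $T_{c_i}^kT_{c_i'}^k$ acts trivially on the other planes. On the plane spanned by $c_i,c_i'$ it acts by
\[
Z_i=\begin{pmatrix}1-k^2P_i\overline{P_i}&kP_i\\-k\overline{P_i}&1\end{pmatrix},\qquad\det Z_i=1 .
\]
After specialization, $\deg P_i=\delta_i$ and $\deg\overline{P_i}=0$, and both have leading coefficient $1$. Hence
\[
t^{-\delta_i}Z_i=\begin{pmatrix}-k^2&k\\0&0\end{pmatrix}+\text{terms of negative degree}.
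\]
It follows that $Z_i^N$ has degree $N\delta_i$, and that its upper left entry $z_i$ has exactly this degree. Gaussian elimination gives
\[
Z_i^N=\begin{pmatrix}1&0\\ *&1\end{pmatrix}\begin{pmatrix}z_i&0\\0&z_i^{-1}\end{pmatrix}\begin{pmatrix}1&*\\0&1\end{pmatrix},
\]
where the starred entries have degree at most $0$. The triangular factors and their inverses have degree $0$, so they preserve degrees on $E_\phi$ and on its dual.

Put $\delta=\sum_i\delta_i$ and $\delta_{\min}=\min_i\delta_i$. The product of the diagonal factors multiplies $c_1\wedge\dots\wedge c_{g-1}$ by $z=\prod_iz_i$, which has degree $N\delta$. Every other basis vector of $E_\phi$ omits some $c_i$, and so is multiplied by an element of degree at most $N\delta-N\delta_{\min}$. Thus there are a vector $v$, a functional $\eta$ and an operator $\mathcal R$ such that
\begin{equation}\label{rankone}
Zw=z\,\eta(w)\,v+\mathcal Rw,\qquad\deg v=\deg\eta=0,\qquad\deg\mathcal R\le N\delta-N\delta_{\min}.
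\end{equation}

We also have $\langle Zc_1,c_1'\rangle=z_1\langle c_1,c_1'\rangle\ne0$. Since $d_1=c_1$ and $d_r=c_1'$, this gives $i(d_r,Zd_1)>0$.

\subsection*{\it Step 4:} We compare degrees. Lift $\alpha$ and $\gamma$ to $\Sigma_\phi$, and set
\[
\xi(u_1\wedge\dots\wedge u_{g-1})=\det\bigl(\langle u_j,\alpha_i\rangle\bigr),\qquad w=\gamma_1\wedge\dots\wedge\gamma_{g-1}.
\]
Let $F_{\phi,\alpha}$ be the polynomial given by Step 2 for the pair $(\xi,v)$. Let $G_{\phi,\gamma}$ be the one for the pair $(\eta,w)$. If $\xi$ or $w$ is zero, take the corresponding polynomial to be $1$; the determinant in the theorem then vanishes, and there is nothing to prove.

Suppose that $F_{\phi,\alpha}(\m)$ and $G_{\phi,\gamma}(\m')$ are non-zero. Write $s=s(\m)$, $s'=s(\m')$ and $a=\deg\xi+\deg w$. By \eqref{general} and \eqref{rankone},
\begin{align*}
\deg\bigl(z\,\xi(sv)\,\eta(s'w)\bigr)&\ge a+N\delta-2\kappa,\\
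\deg\xi(s\mathcal Rs'w)&\le a+N\delta-N\delta_{\min}+2\kappa,\\
\deg\xi(ss'w)&\le a+2\kappa .
\end{align*}
Our choice of $N$ gives $N\delta\ge N\delta_{\min}>4\kappa$. So the first of these degrees exceeds the other two, and
\[
\deg\xi(sZs'w)>\deg\xi(ss'w).
\]

Both $\xi(sZs'w)$ and $\xi(ss'w)$ are determinants of intersection numbers of closed curves, so they lie in $\Z[t^{\pm1}]$. By \eqref{twist}, $Z$ acts trivially on $H_1(\Sigma_\phi;\Z)$ modulo $k$. The two determinants are therefore congruent modulo $k$. The first has the larger degree, so its leading coefficient is divisible by $k$.
\end{proof}

\subsection{A block for all classes:}
Every non-zero $\phi\in H^1(\Sigma;\R)$ can be moved into $\cone$ by a mapping class. Indeed, choose a non-separating curve on which $\phi$ is non-zero and whose dual class lies in $\cone$, and twist about it many times in the appropriate direction. By compactness of the unit sphere, there are $h_1,\dots,h_l\in\Gamma$ such that every non-zero $\phi$ satisfies $h_j^*\phi\in\cone$ for some $j$.

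For each $j$, choose a separating curve $u_j$ that crosses both $h_j(d_r)$ and $h_{j+1}(d_1)$, with indices modulo $l$. The \emph{magic block} is
\begin{equation}\label{block}
B=\prod_{j=1}^{l}\Bigl(h_j\,s(\m_j)\,Z\,s(\m_j')\,h_j^{-1}\;T_{u_j}^{p_j}\Bigr).
\end{equation}
Its \emph{exponents} are the $l(2r+1)$ integers $\m_j,\m_j',p_j$. The block is a product of twists about a finite set of separating curves that does not depend on $k$. In particular it acts trivially on $H$, whatever its exponents are.

We will use the following elementary bound. If $I\subset\Z$ has $J$ elements, then a non-zero polynomial of degree at most $D$ in $q$ variables vanishes on at most a proportion $D/J$ of $I^q$.

\section{Proof of Theorem~\ref{walk}}\label{walks}

Call $\mu$ \emph{admissible} if the semigroup generated by its support is a group that contains a non-zero power of every separating twist. The measures in Theorems~\ref{walk} and~\ref{torelli} are admissible. A \emph{rule} assigns to some elements $f\in\Gamma$ a primitive class $\phi(f)\in H^1(M(f);\Z)$. We require that the assignment, including whether it is defined, depends only on the action of $f$ on $H$.

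\begin{proposition}\label{oneclass}
Let $\mu$ be admissible, let $k\ge2$, and let $\beta$ be any of the systems allowed in Section~\ref{alexander}. There are $C,c>0$ such that, for every rule and every $n$, the following event has probability at most $Ce^{-cn}$: the class $\phi(w_n)$ is defined, and the leading coefficient of $\Delta_{\phi(w_n)}$ is not divisible by $k$.
\end{proposition}

\begin{proof}
We first locate many magic blocks in the walk, and then show that they are unlikely all to fail.

\subsection*{\it Step 1:} Choose $e\ge1$ such that the identity lies in $\supp\mu^{*e}$. We may replace $k$ by a multiple of itself. So we may assume that, for each curve $c$ used in \eqref{block}, $T_c^k$ lies in the support of $\mu^{*je}$ for some $j\ge1$.

Let $J=16r$ and $I=\{k,2k,\dots,Jk\}$. Let $\nu$ be the law of the block $B$ when its exponents are independent and uniform in $I$. Padding with the identity shows that $\supp\nu\subset\supp\mu^{*L}$ for some $L$. Since $\nu$ has finite support, we can write
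\[
\mu^{*L}=\varepsilon\nu+(1-\varepsilon)\mu'
\]
with $0<\varepsilon<1$ and $\mu'$ a probability measure.

Thus $w_n$ has the law of a product of $\lfloor n/L\rfloor$ independent factors, followed by fewer than $L$ steps of the walk. Each factor is a magic block with uniform exponents with probability $\varepsilon$, and has law $\mu'$ otherwise. Let $q$ be the number of magic blocks. By the Chernoff bound, $q\ge\frac\varepsilon2\lfloor n/L\rfloor$ outside an event of exponentially small probability.

\subsection*{\it Step 2:} Condition on the positions of the magic blocks and on all the other factors. This fixes the action on $H$ of every initial segment of the product of factors. In particular it fixes $\phi=\phi(w_n)$, which we may assume is defined. It also fixes the systems $\alpha=\alpha(\phi)$ and $\gamma=\beta(w_n^*\phi)$.

For each magic block, let $f$ be the product of the factors before it, and choose $j$ with $h_j^*f^*\phi\in\cone$. Condition also on all exponents of this block other than $\m_j$ and $\m_j'$. After renumbering,
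\[
w_n=f_0Y_1f_1Y_2\cdots Y_qf_q,\qquad Y_i=s(\m_i)Zs(\m_i').
\]
Here the $f_i$ are fixed, and the vectors $\m_i,\m_i'$ are independent and uniform in $I^r$. Each class $\phi_i=(f_0f_1\cdots f_{i-1})^*\phi$ lies in $\cone$.

\subsection*{\it Step 3:} Write $w_n=A_iY_iA_i'$, where $A_i$ is the product to the left of $Y_i$ and $A_i'$ is the product to the right. By Lemma~\ref{det},
\[
\Delta_\phi=D_{\phi_i}\bigl(A_i^{-1}\alpha,\ Y_iA_i'\gamma\bigr).
\]
Say that $i$ \emph{fails on the left} if $F_{\phi_i,A_i^{-1}\alpha}(\m_i)=0$. Say that it \emph{fails on the right} if $G_{\phi_i,A_i'\gamma}(\m_i')=0$. If the leading coefficient of $\Delta_\phi$ is not divisible by $k$, then by Theorem~\ref{magic} every $i$ fails on at least one side. So at least $q/2$ indices fail on the same side.

The polynomial $F_{\phi_i,A_i^{-1}\alpha}$ is determined by the exponents of $Y_1,\dots,Y_{i-1}$. Given these, $i$ fails on the left with probability at most $r/J=1/16$. Revealing the exponents from left to right, we see that a given set of at least $q/2$ indices all fail on the left with probability at most $4^{-q}$. Revealing them from right to left gives the same bound on the right.

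There are at most $2^q$ sets of indices. So the conditional probability of our event is at most $2\cdot2^q\cdot4^{-q}=2^{1-q}$. With Step 1, this proves the proposition.
\end{proof}

It remains to control the Betti number. The argument is a standard use of expansion, as in Kowalski \cite{Kow}. We include it because $\mu$ need not be symmetric or finitely supported.

\begin{lemma}\label{betti}
In the setting of Theorem~\ref{walk}, the probability that $b_1(M(w_n))\ge2$ decays exponentially.
\end{lemma}

\begin{proof}
Let $e$ be as in Step 1 above. A commutator $aba^{-1}b^{-1}$ and the trivial word $aa^{-1}bb^{-1}$ are products of the same number of elements of $\supp\mu$. Follow the first by $e-1$ copies of the second. This writes the commutator as a product whose length is a multiple of $e$. The commutator subgroup $\Gamma'$ has finite index in $\Gamma$, so it is finitely generated. Hence, for some $L$, the support of $\mu^{*L}$ contains the identity and a finite generating set of $\Gamma'$.

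The image of $\Gamma'$ in $\Sp(2g,\Z)$ has finite index, and so has property (T) \cite{BHV}. For each odd prime $p$ it maps onto the perfect group $G_p=\Sp(2g,\mathbb F_p)$. So every unit vector in $\ell^2(G_p)$ with sum zero is moved a definite distance by one of the generators. Therefore convolution by $\mu^{*L}$ has norm at most some $\theta<1$ on these vectors, uniformly in $p$. For $X\subset G_p$ this gives
\[
\mathbb P(w_n\bmod p\in X)\le\frac{|X|}{|G_p|}+\theta^{\lfloor n/L\rfloor}|G_p|^{1/2}.
\]

Complete $\beta$ to a cut system. If $b_1(M(f))\ge2$, then the image under $f$ of the Lagrangian spanned by this cut system is not transverse to the Lagrangian of meridians of $V$. The same is then true modulo $p$. The proportion of Lagrangians in $\mathbb F_p^{2g}$ that are transverse to a given one is $\prod_{i=1}^g(1+p^{-i})^{-1}\ge1-2/p$. So the probability in question is at most
\[
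2/p+\theta^{\lfloor n/L\rfloor}p^{g^2+g}.
\]
Take $p$ comparable to $e^{cn}$, with $c>0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{walk}]
When $b_1(M(f))=1$, let $\phi(f)$ be a generator of $H^1(M(f);\Z)$, chosen in terms of the action of $f$ on $H$. If such a manifold fibers, then $\phi(f)$ is the class of a fibration. By Lemma~\ref{det}, the leading coefficient of $\Delta_{\phi(f)}$ is then $\pm1$. The theorem follows from Proposition~\ref{oneclass} and Lemma~\ref{betti}.
\end{proof}

\section{Proof of Theorem~\ref{torelli}}\label{fixed}

Choose $\beta$ so that $M=M(1)$ and $M_n=M(w_n)$. The group $H^1(M_n;\Z)$ does not depend on $n$. Let $b$ be its rank. If $b=0$ there is nothing to prove, and if $b=1$ the theorem follows from Proposition~\ref{oneclass}. Assume that $b\ge2$. We show that only polynomially many classes need to be tested.

Let $A$ be the free part of $H_1(M_n;\Z)$, and let $\Delta\in\Z[A]$ be the multivariable Alexander polynomial of $M_n$. It is the greatest common divisor of the minors of size $g-1$ of the Alexander matrix of the Heegaard presentation. McMullen \cite[Theorem 5.1]{McM} shows that these minors generate the ideal $\mathfrak m^p\cdot(\Delta)$. Here $\mathfrak m$ is the augmentation ideal, $p=2$ if $M_n$ is closed, and $p=1$ otherwise. Specializing at a primitive class $\phi$ gives, up to a unit,
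\begin{equation}\label{special}
\Delta_\phi=(t-1)^p\,\phi(\Delta).
\end{equation}

Each element of $\supp\mu$ has a lift to $\Sigma_H$ that commutes with the deck group, and so moves points a bounded distance. Thus the lifts of the curves $w_n(\beta)$ have diameter $O(n)$. The monomials in a row of the Alexander matrix record where such a lift crosses the lifted meridians of $V$. Hence the support of each minor has diameter $O(n)$ in $A\cong\Z^b$. If $\Delta\ne0$, it divides a non-zero minor, so its support also has diameter $O(n)$.

Suppose that $M_n$ fibers. The fibered classes are the integral points of an open cone \cite{Thu}. So there is a primitive fibered class $\phi$ that is injective on the support of $\Delta$. By Lemma~\ref{det} and \eqref{special}, $\Delta\ne0$, and the point $v$ of its support that maximizes $\phi$ has coefficient $\pm1$.

Consider the linear inequalities $\psi(v)-\psi(v')\ge1$ in the unknown $\psi\in\R^b$, where $v'$ runs over the other points of the support. They have the solution $\phi$, and their coefficients are integers of size $O(n)$. Applying Cramer's rule on a minimal face of the set of solutions, and clearing denominators, gives a non-zero integral solution of size $O(n^b)$. Dividing by a common factor gives a primitive class $\psi$ of size $O(n^b)$ that is maximized on the support only at $v$. By \eqref{special}, $\Delta_\psi$ has leading coefficient $\pm1$.

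There are $O(n^{b^2})$ classes of this size. Apply Proposition~\ref{oneclass} to each of them, viewed as a constant rule on the Torelli group, and add the probabilities. This proves Theorem~\ref{torelli}. \qed

\section{Proof of Theorem~\ref{count}}\label{counting}

We return to a system $\beta$ of $g-1$ curves with connected complement. The plan is to show that the fibered gluings form a sparse set in a combinatorial sense, and that every such set has density zero.

\subsection{Sparse sets:}

\begin{definition}
A set $X\subset\Gamma$ is \emph{sparse} if there are a constant $C$ and curves $a_1,\dots,a_q$, with $i(a_j,a_{j+1})>0$ for all $j$, that have the following property. Put $A(\m)=T_{a_1}^{m_1}\cdots T_{a_q}^{m_q}$. For all $f,f'\in\Gamma$ and every finite non-empty $I\subset\Z$, the proportion of $\m\in I^q$ with $fA(\m)f'\in X$ is at most $C/|I|$.
\end{definition}

The union of two sparse sets is sparse. To see this, concatenate the two lists, with one curve between them that crosses both of its neighbors.

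\begin{lemma}\label{sparse}
Let $k\ge2$. Let $X_1$ be the set of $f$ with $b_1(M(f))\ge2$. Let $X_2$ be the set of $f$ for which $b_1(M(f))=1$ and, for some generator $\phi$ of $H^1(M(f);\Z)$, the leading coefficient of $\Delta_\phi$ is not divisible by $k$. Then $X_1$ and $X_2$ are sparse.
\end{lemma}

\begin{proof}
Fix $g-1$ curves from a cut system of meridians of $V$. The determinant of their algebraic intersection numbers with $f(\beta)$ is a non-zero polynomial function on $\Sp(2g,\mathbb C)$, and it vanishes for $f\in X_1$. The logarithms of the transvections given by Dehn twists span the symplectic Lie algebra. Choose curves $a_j$ whose logarithms span it, and insert further curves so that neighbors cross.

The map $\m\mapsto A(\m)$ extends to a polynomial map $\mathbb C^q\to\Sp(2g,\mathbb C)$. Its derivative at $0$ is onto, so its image is Zariski dense. Hence the determinant at $fA(\m)f'$ is a non-zero polynomial in $\m$, of degree bounded independently of $f$ and $f'$. So $X_1$ is sparse.

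For $X_2$ we use the block \eqref{block}. Moving the fixed factors to the right by conjugation writes it as $B=A(\m)h$, where $\m$ lists all its exponents and $h$ is fixed. Neighboring curves in the resulting list cross, by Corollary~\ref{span}, the last assertion of Theorem~\ref{magic}, and the choice of the $u_j$.

The first cohomology of $M(fBf')$ does not depend on the exponents. Suppose that it has rank one, and let $\phi$ be one of its two generators. Choose $j$ with $h_j^*f^*\phi\in\cone$, and fix all exponents other than $\m_j$ and $\m_j'$. By Lemma~\ref{det} and Theorem~\ref{magic}, the leading coefficient of $\Delta_\phi$ is divisible by $k$ for all but a proportion $2r/|I|$ of the remaining choices. So $X_2$ is sparse.
\end{proof}

\subsection{Results from dynamics:}
Let $m_{Th}$ be the Thurston measure on $\ml$. It is $\Gamma$-invariant and homogeneous of degree $6g-6$. Mirzakhani \cite{Mir} proved that, for some $c_\beta>0$,
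\begin{equation}\label{mirzakhani}
\frac1{L^{6g-6}}\sum_{\gamma\in\Gamma\beta}\delta_{\gamma/L}\longrightarrow c_\beta\,m_{Th}\qquad(L\to\infty),
\end{equation}
where the convergence is against continuous functions of compact support.

Fix a non-classical interval exchange on $\Sigma$ in the principal stratum whose generalized permutation is strongly irreducible \cite{Boi-Lan}. This is a train track with one switch whose complementary regions are triangles. The laminations that it carries form a closed cone $W\subset\ml$ with non-empty interior. The widths of the bands are linear coordinates on $W$, in which $m_{Th}$ is a Lebesgue measure.

Let $|\lambda|$ be the sum of the widths, and let $W^1=\{|\lambda|=1\}$. The stages of Rauzy induction of length $n$ partition $W^1$, up to a null set, into finitely many \emph{cylinders}. These partitions refine as $n$ grows.

\begin{theorem}[Gadre \cite{Gad}]\label{distortion}
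There is $C_0>1$ such that, for almost every $x\in W^1$, the following hold.
\begin{enumerate}
\item The cylinders that contain $x$ shrink to $x$.
\item Infinitely many of these cylinders have the form $\bar f(W^1)$. Here $f\in\Gamma$ maps $W$ linearly into itself, and $\bar f(u)=fu/|fu|$. Both $|fu|$ and the Jacobian of $\bar f$ vary by a factor of at most $C_0$ as $u$ ranges over $W^1$.
\end{enumerate}
\end{theorem}

Part (1) is the unique ergodicity theorem of \cite[Section 12]{Gad}. Part (2) is the uniform distortion theorem \cite[Theorem 1.2]{Gad}, applied repeatedly. A stage with the initial combinatorics is the image of the initial track under a mapping class, because the complementary regions are disks. The bounds on $|fu|$ and on the Jacobian are equivalent, since the Jacobian is a constant times a fixed power of $|fu|$ by \cite[Section 8]{Gad}.

\subsection{Sparse sets have density zero:}

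\begin{proposition}\label{density}
Let $\mathcal Z\subset\Gamma\beta$, and suppose that $\{f:f\beta\in\mathcal Z\}$ is sparse. Then the number of $\gamma\in\mathcal Z$ with $\ell(\gamma)\le L$ is $o(L^{6g-6})$.
\end{proposition}

\begin{proof}
Restrict the sum in \eqref{mirzakhani} to $\mathcal Z$, and take a limit along a subsequence. The limit has the form $c_\beta\,\rho\,m_{Th}$, with $0\le\rho\le1$. Since $\{\ell\le1\}$ is compact, it is enough to show that $\rho=0$ almost everywhere for every such limit.

\subsection*{\it Step 1:} Let $C$, $a_j$ and $A(\m)$ be as in the definition of a sparse set. For each $f\in\Gamma$ and each $\gamma\in\Gamma\beta$, we have $fA(\m)\gamma\in\mathcal Z$ for at most a proportion $C/|I|$ of the $\m\in I^q$. Sum this over $\gamma$ against a non-negative test function and pass to the limit. By the invariance of $m_{Th}$,
\begin{equation}\label{average}
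\frac1{|I|^q}\sum_{\m\in I^q}\rho\bigl(fA(\m)\lambda\bigr)\le\frac C{|I|}\qquad\text{for almost every }\lambda\in\ml .
\end{equation}
We use no other property of $\rho$ from now on.

This property is preserved if $\rho$ is composed with a mapping class, or if all the $a_j$ are moved by the same mapping class. The action of $\Gamma$ on projective laminations is minimal. So we may assume that $a_1$ lies in the interior of $W$. Also, the translates of $W$ cover $\ml$, so it is enough to show that $\rho=0$ almost everywhere on $W$.

\subsection*{\it Step 2:} We zoom in at a typical point. For $u\in W^1$ and $\sigma\in\R$, put $\rho_u(\sigma)=\rho(e^\sigma u)$. By Theorem~\ref{distortion}(1), the cylinders generate the Borel sets up to null sets.

Fix an integer $R\ge1$. Apply martingale convergence to the functions $u\mapsto\|\rho_u-\psi\|_{L^1[-R,R]}$, with $\psi$ in a countable dense subset of $L^1[-R,R]$. It follows that, for almost every $x$ and for all $R$, the averages of $\|\rho_u-\rho_x\|_{L^1[-R,R]}$ over the cylinders containing $x$ tend to zero.

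Fix such a point $x$ that also satisfies Theorem~\ref{distortion}(2), and let $f_1,f_2,\dots$ be the mapping classes provided there. For $\lambda\in W$, put
\[
\theta_j(\lambda)=\frac{|f_j\lambda|}{|f_jx|},\qquad\rho^{(j)}(\lambda)=\rho\Bigl(\frac{f_j\lambda}{|f_jx|}\Bigr).
\]
The $\theta_j$ are linear, and take values in $[1/C_0,C_0]$ on $W^1$. After passing to a subsequence, they converge to a linear function $\theta$ that is positive on $W^1$.

For $\lambda=e^\sigma u$ we have $\rho^{(j)}(\lambda)=\rho_{\bar f_j(u)}(\log\theta_j(\lambda))$. By the bound on the Jacobian of $\bar f_j$ and the choice of $x$,
\[
\int_{W^1}\|\rho_{\bar f_j(u)}-\rho_x\|_{L^1[-R,R]}\,du\longrightarrow0\qquad\text{for every }R .
\]
Translation is continuous in $L^1_{\rm loc}(\R)$. So $\rho^{(j)}$ converges in $L^1_{\rm loc}(W\setminus\{0\})$ to the function $\rho_x(\log\theta(\lambda))$.

Now apply \eqref{average} with $f=f_j$ and with $\lambda$ divided by $|f_jx|$, and let $j\to\infty$. We get
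\begin{equation}\label{limit}
\frac1{|I|^q}\sum_{\m\in I^q}\rho_x\bigl(\log\theta(A(\m)\lambda)\bigr)\le\frac C{|I|}
\end{equation}
for almost every $\lambda$ such that all the $A(\m)\lambda$ lie in $W$.

\subsection*{\it Step 3:} We choose $I$ so that the terms in \eqref{limit} are nearly equal. For a curve $a$ and laminations $\lambda,\lambda'$, we have the inequality
\[
\bigl|\,i(T_a^m\lambda,\lambda')-|m|\,i(a,\lambda)\,i(a,\lambda')\bigr|\le i(\lambda,\lambda').
\]
For curves this is \cite[Proposition 3.4]{Far-Mar}, and it extends to laminations by continuity. It shows that $T_a^m\lambda/m\to i(a,\lambda)\,a$ as $m\to+\infty$, locally uniformly in $\lambda$.

Fix $J$, and take $I=\{n+1,\dots,n+J\}$. By induction on $q$, as $n\to\infty$,
\[
\frac{A(\m)\lambda}{n^q}\longrightarrow i(a_q,\lambda)\prod_{j<q}i(a_j,a_{j+1})\cdot a_1,
\]
uniformly in $\m\in I^q$. If $i(a_q,\lambda)>0$, the limit lies in the interior of $W$.

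By Fubini's theorem, we can choose $\lambda$ with $i(a_q,\lambda)>0$ so that, for all large $n$, \eqref{limit} holds at almost every point of the ray through $\lambda$. Along this ray it reads
\[
\frac1{J^q}\sum_{\m\in I^q}\rho_x(\sigma+\epsilon_{\m})\le\frac CJ\qquad\text{for almost every }\sigma\in\R,
\]
where $\max_{\m}|\epsilon_{\m}|\to0$ as $n\to\infty$. By continuity of translation, $\rho_x\le C/J$ almost everywhere. Since $J$ is arbitrary, $\rho_x=0$. This holds for almost every $x\in W^1$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
The manifold $M(f)$ depends only on the multicurve $f(\beta)$. If it fibers, then $f\in X_1\cup X_2$ by Lemma~\ref{det}. By Lemma~\ref{sparse} and Proposition~\ref{density}, the number of such multicurves with $\ell\le L$ is $o(L^{6g-6})$. By \eqref{mirzakhani}, the number of all multicurves in $\Gamma\beta$ with $\ell\le L$ is asymptotic to a positive multiple of $L^{6g-6}$.
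\end{proof}

\end{document}
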